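\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\numberwithin{equation}{section}
\journal{}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{frontmatter}
\title{\textbf{Random lifts of Ramanujan graphs via parity-closed walks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $2$-lifts of a graph $G$ correspond to the signed graphs on $G$. The average spectral moments of these count the parity-closed walks in $G$, that is, the closed walks in which no edge occurs an odd number of times. For graphs of bounded degree, we bound the number of such walks of length $2\ell$ in terms of the spectral radii of the subgraphs on $O(\ell)$ vertices, losing only a factor $1+\eps$ per step. It follows that almost all signed graphs on a large $d$-regular graph with second eigenvalue $\lambda_2$ have spectral radius at most $\max\{\lambda_2,2\sqrt{d-1}\}+o(1)$. Thus, almost every $2$-lift of every large Ramanujan graph is near-Ramanujan, and for Ramanujan graphs of any fixed degree the signing conjecture of Bilu and Linial holds up to an error that tends to zero. The same bound holds, up to any fixed $\eps>0$, for abelian lifts of exponentially large order, and we find such lifts in deterministic polynomial time. For Ramanujan base graphs we also treat arbitrary groups. Finally, we show that all eigenvalues of a typical signed graph on a given graph of bounded degree have approximate eigenvectors of logarithmic support.
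\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $G=(V,E)$ be a graph on $n$ vertices and let $\pi:E\rightarrow\{\pm1\}$ be a sign function. The signed graph $G_\pi$ determines a $2$-lift of $G$, whose spectrum consists of the spectrum of $G$ and that of $G_\pi$. With the aim of constructing Ramanujan graphs by repeated lifting, Bilu and Linial \cite{BL} conjectured that every $d$-regular graph has a sign function for which the spectral radius satisfies
\begin{align}\label{eq:BL}
\rho(G_\pi)\leq 2\sqrt{d-1}.
\end{align}
Marcus, Spielman, and Srivastava \cite{MSS} proved this for bipartite graphs. In general it is false, as was shown by Xu \cite{Xu} for $d=3$ and by Beiruty \cite{Bei1} for all $d\geq3$, and the best general upper bound in the literature is $\sqrt{5(d-1)}$ \cite{Bei2}. The case that motivated the conjecture, in which $G$ itself is Ramanujan, is still open \cite{Xu}.

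For such base graphs, it is natural to ask whether a random sign function comes close to \eqref{eq:BL}. Agarwal, Chandrasekaran, Kolla, and Madan \cite{ACKM} showed that if the nontrivial eigenvalues of $G$ are at most $\lambda$ in absolute value, then $\rho(G_\pi)\leq\lambda+O(\sqrt d)$ with high probability. Lata{\l}a \cite{Lat} bounded the mean of $\rho(G_\pi)$ for every graph, up to a constant factor, by $\sqrt d$ plus the largest spectral radius of a subgraph with $\ln n$ edges. For a Ramanujan graph, both results miss \eqref{eq:BL} by a constant factor. Mohanty, O'Donnell, and Paredes \cite{MOP} did obtain $2\sqrt{d-1}+o(1)$, but under a combinatorial assumption instead of a spectral one: every ball of radius $r\gg(\ln\ln n)^2$ must contain at most one cycle.

Our starting point is the work of Chen, van Dam, and Bu \cite{CDB} on power hypergraphs. They call a closed walk \emph{parity-closed} if every edge has even multiplicity in it, and they identify the number $P_{2\ell}$ of these walks of length $2\ell$ with the average spectral moment of the signed graphs on $G$. By sorting the walks according to the subgraph that they cover, and comparing with the spectral radii of these subgraphs, they find the dominant contribution for a fixed graph as $\ell\rightarrow\infty$.

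Here, we will make such a comparison for walks that are too short to cover the graph. Let $\rho_s(G)$ be the largest spectral radius of a subgraph of $G$ on at most $s$ vertices. We will show that for maximum degree $d$ and $0<\eps\leq1$, there is a constant $K=K(d,\eps)$ such that
\begin{align*}
P_{2\ell}\leq n\left((1+\eps)\rho_{K\ell}(G)\right)^{2\ell}
\end{align*}
for all $\ell$. Small subgraphs are controlled by the second eigenvalue, so this answers the above question. For fixed $d\geq 3$ and every $d$-regular Ramanujan graph, almost all sign functions satisfy
\begin{align*}
\rho(G_\pi)\leq2\sqrt{d-1}+O\left(\frac{\ln\ln n}{\ln n}\right).
\end{align*}
We do not remove the error term, so the exact inequality \eqref{eq:BL} for Ramanujan graphs remains open.

Because $\ell$ may be as large as a constant times $n$, we can also treat lifts of exponentially large order $k$. For abelian groups, no larger order is compatible with good expansion \cite{ACKM}. Jeronimo, Mittal, O'Donnell, Paredes, and Tulsiani \cite{JMOPT}, motivated by quantum LDPC codes, constructed abelian lifts of suitable base graphs with nontrivial eigenvalues at most $2\sqrt{d-1}+\eps$ for $k\leq2^{n^{\delta}}$, where $\delta=\delta(d,\eps)>0$ is small. For $k=2^{\Theta(n)}$, their bound is $\sqrt d$ times a power of $\ln d$. We obtain $2\sqrt{d-1}+\eps$ for all $k\leq e^{cn}$, again in deterministic polynomial time.

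Our counting does not encode walks. We cut a parity-closed walk into two halves. The edges that one half uses an odd number of times contain a path between its end points, so a sparse random sample of these edges reveals approximately where it ends. This confines the walk to a small subgraph. The observation about paths was used by Chatterjee \cite{Cha} to prove disorder chaos in the Edwards--Anderson spin glass. The sampling is related to the random restrictions of Linial, Mansour, and Nisan \cite{LMN}, and it plays the role of the partition of unity in the IMS localization formula \cite{Sim}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains notation and lemmas on lifts (Section \ref{sec:lifts}), small subgraphs (Section \ref{sec:small}), and the Hoeffding decomposition (Section \ref{sec:hoeffding}).

Section \ref{sec:local} develops the main tool. It has a part on switching and paths (Section \ref{sec:paths}) and a part on sampling (Section \ref{sec:sampling}), which ends with Proposition \ref{pro:local}. In Section \ref{sec:walks}, we derive from it the bound on the average spectral moments (Theorem \ref{thm:moments}), and hence on the number of parity-closed walks.

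In Section \ref{sec:signed}, we turn to regular graphs and prove our main result on $2$-lifts, Theorem \ref{thm:main}. Lifts of larger order follow in Section \ref{sec:large}, first for abelian groups (Theorem \ref{thm:abelian}) and then for arbitrary groups (Theorem \ref{thm:groups}).

In Section \ref{sec:spectrum}, we return to arbitrary graphs of bounded degree, and show that the entire spectrum of a random signed graph can be detected on $O(\ln n)$ vertices at a time (Theorem \ref{thm:spectrum}).

\section{Preliminaries}\label{sec:prelim}

Throughout, $G=(V,E)$ is a simple graph with $n$ vertices, at least one edge, and maximum degree at most $d$, where $d\geq3$. We write $\rho(M)$ for the spectral radius of a real symmetric matrix $M$, and $\|\cdot\|_2$ for the Euclidean norm of a vector and the Frobenius norm of a matrix. A connected $d$-regular graph is \emph{Ramanujan} if its eigenvalues other than $\pm d$ have absolute value at most $2\sqrt{d-1}$. For a $d$-regular graph with second largest eigenvalue $\lambda_2$, we put
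\[
\lambda(G)=\max\{\lambda_2,\,2\sqrt{d-1}\}.
\]
Thus, $\lambda(G)\leq d$, and $\lambda(G)=2\sqrt{d-1}$ if $G$ is Ramanujan.

\subsection{Signed graphs and lifts}\label{sec:lifts}

Let $\Gamma$ be a transitive group of permutations of $[k]=\{1,\ldots,k\}$, where $k\geq2$. A \emph{gain function} $\pi$ assigns an element $\pi(u,v)\in\Gamma$ to each ordered pair of adjacent vertices, such that $\pi(v,u)=\pi(u,v)^{-1}$. After orienting the edges, we identify the set $\Pi$ of gain functions with $\Gamma^E$. The symbols $\Prob$ and $\E$ refer to the uniform distribution on $\Pi$.

The \emph{lift} defined by $\pi$ has vertex set $V\times[k]$, and $(v,i)$ is adjacent to $(u,\pi(u,v)i)$ whenever $u$ and $v$ are adjacent. For $\gamma\in\Gamma$, let $\sigma(\gamma)$ be the restriction of the permutation matrix of $\gamma$ to the vectors with sum zero, written in an orthonormal basis. This is an orthogonal matrix of order $k-1$, and transitivity gives
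\begin{align}\label{eq:meanzero}
\sum_{\gamma\in\Gamma}\sigma(\gamma)=0.
\end{align}
Let $A(\pi)$ be the symmetric block matrix whose $(u,v)$-block is $\sigma(\pi(u,v))$ if $u$ and $v$ are adjacent, and zero otherwise. The spectrum of the lift consists of the spectrum of $G$ and that of $A(\pi)$. The eigenvalues of $A(\pi)$ are called the \emph{new eigenvalues}, and we write
\[
\rho(G_\pi)=\rho(A(\pi))\quad\text{and}\quad \mathrm{S}_{j}(G_\pi)=\tr A(\pi)^{j}.
\]

If $\Gamma=S_k$, then we obtain a uniformly random $k$-lift. If $\Gamma$ is abelian, then it has order $k$ and acts regularly. If $k=2$, then we identify $\Gamma$ with $\{\pm1\}$, and $A(\pi)$ is the adjacency matrix of the signed graph $G_\pi$.

\begin{lem}\cite[Theorem 3.1]{CDB}\label{lem:CDB}
If $k=2$, then $P_{j}=\E\,\mathrm{S}_{j}(G_\pi)$.
\end{lem}

For $Y\subseteq E$, let $A_Y(\pi)$ be obtained from $A(\pi)$ by replacing the blocks of the edges in $Y$ by zero. This matrix does not depend on the gains of the edges in $Y$.

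\subsection{The spectral radius of small subgraphs}\label{sec:small}

For $S\subseteq V$, let $G[S]$ be the induced subgraph, and let $M[S]$ be the corresponding principal submatrix of a block matrix $M$. For real $s\geq0$, we have $\rho_s(G)=\max\{\rho(G[S]):|S|\leq s\}$, where the empty set contributes $0$. Let $b_r(G)$ be the largest spectral radius of a subgraph induced on a ball of radius $r$.

\begin{lem}\label{lem:small}
The following hold.\\
$(a)$ $\rho(A_Y(\pi)[S])\leq\rho(G[S])\leq d$ for all $\pi$, $Y$, and $S$.\\
$(b)$ If $G$ is $d$-regular, then $\rho_s(G)\leq\lambda(G)+ds/n$.\\
$(c)$ $\rho_s(G)\leq s^{1/(2r)}b_r(G)$ for every positive integer $r$.
\end{lem}

\begin{proof}
For a vector $y$ with blocks $y_v$, $v\in S$, we have
\[
|y^\top A_Y(\pi)[S]y|\leq2\sum_{\{u,v\}\in E(G[S])}\|y_u\|_2\|y_v\|_2\leq\rho(G[S])\|y\|_2^2,
\]
which gives $(a)$. For $(b)$, let $y\in\mathbb{R}^V$ be a unit vector with at most $s$ nonzero entries. Its projection on the all-ones vector has squared length at most $s/n$, so the quadratic form of the adjacency matrix of $G$ at $y$ is at most $\lambda(G)+ds/n$. For $(c)$, a closed walk of length $2r$ stays within distance $r$ of its starting vertex. Hence $G[S]$ has at most $|S|\,b_r(G)^{2r}$ closed walks of this length, and their number is at least $\rho(G[S])^{2r}$.
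\end{proof}

For non-abelian groups, we will need that Ramanujan graphs have few short cycles. This was proved by Ab\'ert, Glasner, and Vir\'ag.

\begin{lem}\cite{AGV}\label{lem:AGV}
Fix $d\geq3$ and $L$. A $d$-regular Ramanujan graph on $n$ vertices has $o(n)$ cycles of length at most $L$, as $n\rightarrow\infty$.
\end{lem}

\subsection{The Hoeffding decomposition}\label{sec:hoeffding}

Let $\mathcal{H}$ be the space of functions $f$ from $\Pi$ to the real square matrices of order $n(k-1)$, with the Euclidean norm
\[
\|f\|=\left(\E\|f(\pi)\|_2^2\right)^{1/2}.
\]
We use the same norm for a row of $f$, or for its $(v,o)$-block $f_{vo}$, where $v,o\in V$. Products of functions are taken pointwise. For example, $A\in\mathcal H$ and
\begin{align}\label{eq:normmoment}
\|A^\ell\|^2=\E\,\mathrm{S}_{2\ell}(G_\pi).
\end{align}

For $e\in E$, let $J_e$ be the operator that averages a function over the gain of $e$. The $J_e$ are commuting orthogonal projections that act on each matrix entry separately. For $Z\subseteq Y\subseteq E$, put
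\[
Q_{Y,Z}=\prod_{e\in Z}(I-J_e)\prod_{e\in Y\setminus Z}J_e.
\]
For fixed $Y$, these are projections on mutually orthogonal subspaces, and their sum is the identity. Since $A_Y$ does not depend on the gains in $Y$, we have
\begin{align}\label{eq:commute}
Q_{Y,Z}(A_Yf)=A_Y\,Q_{Y,Z}f.
\end{align}

The functions $f^F=Q_{E,F}f$, for $F\subseteq E$, form the \emph{Hoeffding decomposition} of $f$; see \cite[Section 8.3]{OD}. The function $f^F$ depends only on the gains in $F$, and
\begin{align}\label{eq:regroup}
Q_{Y,Z}f=\sum_{F:\,F\cap Y=Z}f^F.
\end{align}
Each entry of $A^j$ is a sum of functions of at most $j$ gains, so $(A^j)^F=0$ if $|F|>j$.

\section{The localization of equivariant functions via random edge sets}\label{sec:local}

In this section, we split functions such as $A^j$ into orthogonal pieces whose columns are, up to a small error, supported on few vertices.

\subsection{Switching and paths}\label{sec:paths}

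For $g:V\rightarrow\Gamma$, the \emph{switched} gain function is $\pi^g(u,v)=g_u\pi(u,v)g_v^{-1}$. We call $f\in\mathcal H$ \emph{equivariant} if
\[
f_{vo}(\pi^g)=\sigma(g_v)f_{vo}(\pi)\sigma(g_o)^{-1}
\]
for all $\pi$, $g$, $v$, and $o$. Switching conjugates $A(\pi)$ by the block diagonal matrix with blocks $\sigma(g_v)$. Hence the powers of $A$, and more generally all functions of $A$ in the sense of the spectral theorem, are equivariant. For fixed $g$, the map $\pi\mapsto\pi^g$ acts bijectively on each coordinate of $\Gamma^E$ separately, so it commutes with every $J_e$. Thus, if $f$ is equivariant, then so is each $f^F$.

For signed graphs and $f=A^j$, the entry $f^F_{vo}$ is $\prod_{e\in F}\pi(e)$ times the number of walks of length $j$ from $o$ to $v$ whose set of edges of odd multiplicity is $F$. Such a set contains a path from $o$ to $v$. The next lemma is the general form of this fact (cf.~\cite{Cha}).

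\begin{lem}\label{lem:path}
Let $f$ be equivariant, let $F\subseteq E$, and let $T$ be the component of the graph $(V,F)$ that contains $v$. Suppose that $o$ is not in $T$, and that $\Gamma$ is abelian or $T$ is a tree. Then $f^F_{vo}=0$.
\end{lem}

\begin{proof}
Fix $\pi\in\Pi$ and $\gamma\in\Gamma$. We construct $g$ such that $g_v=\gamma$, $g_u=1$ for all $u$ outside $T$, and $\pi^g$ agrees with $\pi$ on $F$. If $\Gamma$ is abelian, then we take $g_u=\gamma$ on $T$. If $T$ is a tree, then we root it at $v$ and put $g_w=\pi(u,w)^{-1}g_u\pi(u,w)$ for each child $w$ of $u$. In both cases the gains in $T$ are unchanged. So are the other gains in $F$, because those edges have no end point in $T$.

Since $f^F$ is equivariant and depends only on the gains in $F$, we obtain
\[
f^F_{vo}(\pi)=f^F_{vo}(\pi^g)=\sigma(\gamma)f^F_{vo}(\pi).
\]
Averaging over $\gamma$ and using \eqref{eq:meanzero} gives $f^F_{vo}(\pi)=0$.
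\end{proof}

\subsection{Sampling the edges}\label{sec:sampling}

Let $0<\delta<1$, and let $L\geq1$ and $z\geq0$ be integers. From now on, $Y$ is a random subset of $E$, independent of $\pi$, that contains each edge independently with probability $\delta$. We write $\E_Y$ for the expectation over $Y$.

If $\Gamma$ is abelian, then we let $X_L=\emptyset$. Otherwise, $X_L$ is the set of vertices that lie on a cycle of length at most $L$.

\begin{pro}\label{pro:local}
Let $f$ be equivariant and let $s=2d^L(2z+|X_L|+1)$. There are functions $h_{Y,Z}\in\mathcal H$, for $Z\subseteq Y\subseteq E$, with the following properties.\\
$(a)$ $Q_{Y,Z}h_{Y,Z}=h_{Y,Z}$ and $\|h_{Y,Z}\|\leq\|Q_{Y,Z}f\|$.\\
$(b)$ Each column of $h_{Y,Z}(\pi)$ is supported on a set of vertices which, together with its neighbors, has at most $s$ elements.\\
$(c)$ We have
\[
\E_Y\sum_{Z\subseteq Y}\|Q_{Y,Z}f-h_{Y,Z}\|^2\leq(1-\delta)^L\|f\|^2+\sum_{|F|>z}\|f^F\|^2.
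\]
\end{pro}

\begin{proof}
Let $V(Z)$ be the set of end points of the edges in $Z$, and let $N(Z,o)$ be the set of vertices at distance less than $L$ from $\{o\}\cup X_L\cup V(Z)$. Define
\[
(h_{Y,Z})_{vo}=
\begin{cases}
(Q_{Y,Z}f)_{vo},&\text{if $|Z|\leq z$ and $v\in N(Z,o)$},\\
0,&\text{otherwise}.
\end{cases}
\]
The choice between the two cases does not depend on $\pi$, which gives $(a)$. A ball of radius $L$ has at most $1+d+\cdots+d^L\leq2d^L$ vertices, which gives $(b)$.

By \eqref{eq:regroup} and orthogonality, $\sum_Z\|Q_{Y,Z}f-h_{Y,Z}\|^2$ is the sum of $\|f^F_{vo}\|^2$ over all triples $(F,v,o)$ for which $|F\cap Y|>z$ or $v\notin N(F\cap Y,o)$. The first condition implies $|F|>z$. For $(c)$, it therefore suffices to show that if $f^F_{vo}\neq0$, then $v\notin N(F\cap Y,o)$ has probability at most $(1-\delta)^L$.

Let $T$ be the component of $v$ in $(V,F)$. Suppose first that $T$ has fewer than $L$ edges. By Lemma \ref{lem:path}, it contains $o$ or a vertex of $X_L$. Hence $v\in N(F\cap Y,o)$ for every $Y$.

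Otherwise, $T$ has a connected subgraph that contains $v$ and has exactly $L$ edges. Each of these edges has an end point at distance less than $L$ from $v$. So $v\notin N(F\cap Y,o)$ is only possible if $Y$ contains none of them, which has probability $(1-\delta)^L$.
\end{proof}

\section{The number of parity-closed walks via the spectral radius of small subgraphs}\label{sec:walks}

We now apply Proposition \ref{pro:local} to the powers of $A$, one step at a time. For $0<\eps\leq1$, define
\begin{align}\label{eq:LK}
L=L(d,\eps)=\left\lceil\frac{8}{\eps}\ln\frac{4d}{\eps}\right\rceil\quad\text{and}\quad K=K(d,\eps)=4d^L.
\end{align}

\begin{thm}\label{thm:moments}
Let $0<\eps\leq1$, let $\ell$ be a positive integer, and let $s=K(\ell+|X_L|)$. Then
\begin{align*}
\E\,\mathrm{S}_{2\ell}(G_\pi)\leq n(k-1)\left((1+\eps)\rho_s(G)\right)^{2\ell}.
\end{align*}
\end{thm}

\begin{proof}
Let $\delta=\eps/4$, so that $d(1-\delta)^{L/2}\leq de^{-\delta L/2}\leq\eps/4$. Fix $0\leq j<\ell$ and apply Proposition \ref{pro:local} to $f=A^j$ with $z=\ell-1$. Then $f^F=0$ for $|F|>z$, and the sets in $(b)$ have at most $s$ elements. Put $h_Y=\sum_{Z\subseteq Y}h_{Y,Z}$.

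Let $y$ be a column of $h_{Y,Z}(\pi)$, and let $S$ consist of its support and the neighbors of its support. Multiplying $y$ by $A_Y(\pi)$ only involves the submatrix $A_Y(\pi)[S]$. By Lemma \ref{lem:small}$(a)$, it follows that $\|A_Yh_{Y,Z}\|\leq\rho_s(G)\|h_{Y,Z}\|$.

By \eqref{eq:commute} and $(a)$, the function $A_Yh_{Y,Z}$ is in the range of $Q_{Y,Z}$. For fixed $Y$, these functions are therefore mutually orthogonal, and
\begin{align}\label{eq:near}
\|A_Yh_Y\|^2=\sum_{Z\subseteq Y}\|A_Yh_{Y,Z}\|^2\leq\rho_s(G)^2\sum_{Z\subseteq Y}\|Q_{Y,Z}f\|^2=\rho_s(G)^2\|f\|^2.
\end{align}
Similarly, $\|f-h_Y\|^2=\sum_Z\|Q_{Y,Z}f-h_{Y,Z}\|^2$. From $(c)$ and the Cauchy--Schwarz inequality, we get
\begin{align}\label{eq:far}
\E_Y\|A_Y(f-h_Y)\|\leq d\,\E_Y\|f-h_Y\|\leq d(1-\delta)^{L/2}\|f\|\leq\frac{\eps}{4}\|f\|.
\end{align}

Finally, $\E_YA_Y=(1-\delta)A$. By the triangle inequality, \eqref{eq:near}, and \eqref{eq:far}, we have
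\[
(1-\delta)\|A^{j+1}\|\leq\E_Y\|A_Yf\|\leq\left(\rho_s(G)+\frac{\eps}{4}\right)\|A^j\|.
\]
Since $\rho_s(G)\geq1$ and $(1+\eps/4)/(1-\eps/4)\leq1+\eps$, this gives
\[
\|A^{j+1}\|\leq(1+\eps)\rho_s(G)\|A^j\|.
\]
The result now follows from $\|A^0\|^2=n(k-1)$ and \eqref{eq:normmoment}.
\end{proof}

For signed graphs, there is a lower bound of the same form.

\begin{cor}\label{cor:walks}
Let $0<\eps\leq1$. For every positive integer $\ell$, the number of parity-closed walks of length $2\ell$ in $G$ satisfies
\begin{align*}
\left((1-\eps)\rho_{\eps\ell/d}(G)\right)^{2\ell}\leq P_{2\ell}\leq n\left((1+\eps)\rho_{K\ell}(G)\right)^{2\ell}.
\end{align*}
\end{cor}

\begin{proof}
The upper bound follows from Lemma \ref{lem:CDB} and Theorem \ref{thm:moments}. If $|S|\leq\eps\ell/d$, then all edges of $G[S]$ are positive with probability at least $2^{-\eps\ell/2}\geq(1-\eps)^{2\ell}$. In that case $\mathrm{S}_{2\ell}(G_\pi)\geq\rho(G[S])^{2\ell}$, so Lemma \ref{lem:CDB} also gives the lower bound.
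\end{proof}

We have $\rho(G_\pi)^{2\ell}\leq\mathrm{S}_{2\ell}(G_\pi)$, and $(1+\eps)^{-2}\leq e^{-\eps}$ for $0<\eps\leq1$. Thus, in the notation of Theorem \ref{thm:moments}, Markov's inequality gives
\begin{align}\label{eq:tail}
\Prob\left(\rho(G_\pi)>(1+\eps)^2\rho_s(G)\right)\leq nk\,e^{-\eps\ell}.
\end{align}

\section{The spectral radius of almost all signed graphs on a regular graph}\label{sec:signed}

For regular graphs, Lemma \ref{lem:small}$(b)$ allows us to use walks whose length is linear in $n$. We record the outcome for a general group $\Gamma$, as it will be used again in Section \ref{sec:large}.

\begin{pro}\label{pro:regular}
Let $d\geq3$ and $0<\eps\leq1$. There are positive constants $\eta$, $c$, $L$, and $n_0$, depending only on $d$ and $\eps$, with the following property. If $G$ is $d$-regular, $n\geq n_0$, $k\leq e^{cn}$, and $|X_L|\leq cn$, then
\begin{align}\label{eq:regmoment}
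\E\,\mathrm{S}_{2\ell}(G_\pi)\leq nk\,e^{-\eta\ell}(\lambda(G)+\eps)^{2\ell}\quad\text{for $1\leq\ell\leq4cn/\eta$,}
\end{align}
and $\Prob\left(\rho(G_\pi)>\lambda(G)+\eps\right)\leq e^{-cn}$.
\end{pro}

\begin{proof}
Take $\eta=\eps/(7d)$, $L=L(d,\eta)$, $K=K(d,\eta)$, and $c=\eta^2/(8K)$. For $\ell\leq4cn/\eta$, we have $s=K(\ell+|X_L|)\leq\eta n$. By Lemma \ref{lem:small}$(b)$,
\[
(1+\eta)^2\rho_s(G)\leq(1+3\eta)(\lambda(G)+d\eta)\leq\lambda(G)+7d\eta=\lambda(G)+\eps.
\]
Hence \eqref{eq:regmoment} follows from Theorem \ref{thm:moments}, applied with $\eta$ in place of $\eps$. For $\ell=\lfloor4cn/\eta\rfloor$, Markov's inequality bounds the probability by $n\,e^{cn}e^{1-4cn}$, which is at most $e^{-cn}$ for large $n$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:main}
Fix $d\geq3$. Let $G$ be a $d$-regular graph on $n$ vertices and let $\pi$ be a uniformly random sign function.\\
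$(a)$ For every $\eps>0$, there is a $c=c(d,\eps)>0$ such that, for $n\geq n_0(d,\eps)$, we have $\rho(G_\pi)\leq\lambda(G)+\eps$ with probability at least $1-e^{-cn}$.\\
$(b)$ There is a $C=C(d)$ such that, for $n\geq n_0(d)$, we have
\[
\rho(G_\pi)\leq\lambda(G)+C\,\frac{\ln\ln n}{\ln n}
\]
with probability at least $1-\exp(-n^{1/4})$.\\
In particular, if $G$ is Ramanujan, then these bounds hold with $2\sqrt{d-1}$ in place of $\lambda(G)$.
\end{thm}

\begin{proof}
Here $k=2$ and $X_L=\emptyset$, so $(a)$ follows from Proposition \ref{pro:regular}.

For $(b)$, take $\eps=20\ln d\,\ln\ln n/\ln n$ and $\ell=\lfloor n^{1/3}\rfloor$. For large $n$, we have $\eps\leq1$ and $4d/\eps\leq\ln n$. Then \eqref{eq:LK} gives $L\leq1+2\ln n/(5\ln d)$, and so $K\leq4dn^{2/5}\leq\sqrt n$. By Lemma \ref{lem:small}$(b)$ and \eqref{eq:tail}, we have
\[
\rho(G_\pi)\leq(1+\eps)^2\left(\lambda(G)+dn^{-1/6}\right),
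\]
except with probability at most $2ne^{-\eps\ell}\leq\exp(-n^{1/4})$.
\end{proof}

For Ramanujan graphs, the main term cannot be lowered, not even for the best sign function. Indeed, by Lemma \ref{lem:AGV}, such a graph has a ball that induces a tree and whose radius tends to infinity with $n$. All signed graphs on this tree have the same spectral radius, which tends to $2\sqrt{d-1}$.

If we allow a relative error, then the degree does not have to be fixed.

\begin{cor}\label{cor:alld}
Let $0<\eps\leq1$. The proportion of sign functions with $\rho(G_\pi)\leq(1+\eps)\lambda(G)$ tends to $1$ as $n\rightarrow\infty$, uniformly over all regular graphs $G$ on $n$ vertices of degree at least $3$.
\end{cor}

\begin{proof}
If $d\leq\ln^2n$, then $K(d,\eps/4)=n^{o(1)}$. The result then follows from Lemma \ref{lem:small}$(b)$ and \eqref{eq:tail}, applied with $\eps/4$ and $\ell=\lceil\ln^2n\rceil$.

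For larger $d$, we use a result of Bandeira and van Handel \cite[Corollary 3.12]{BvH}: for $0<\eta\leq\frac12$, there is a constant $c_\eta$ such that
\[
\Prob\left(\rho(G_\pi)\geq2(1+\eta)\sqrt d+t\right)\leq ne^{-t^2/c_\eta}
\]
for all $t\geq0$. Take $\eta=\eps/4$ and $t=\eps\sqrt d/2$. For $d>\ln^2n$, the right hand side tends to $0$, and $(2+\eps)\sqrt d\leq2(1+\eps)\sqrt{d-1}$ for large $n$.
\end{proof}

We can also replace the spectral assumption by a local one.

\begin{cor}\label{cor:balls}
Fix $d\geq3$ and let $r/\ln\ln n\rightarrow\infty$. If $G$ has maximum degree at most $d$, then almost all sign functions satisfy $\rho(G_\pi)\leq b_r(G)+o(1)$.
\end{cor}

\begin{proof}
Apply \eqref{eq:tail} with an arbitrary fixed $\eps$ and $\ell=\lceil\ln^2n\rceil$. Then $(K\ell)^{1/(2r)}\rightarrow1$, so the result follows from Lemma \ref{lem:small}$(c)$.
\end{proof}

A graph with at most one cycle has an orientation with all outdegrees at most $1$. Using $2y_uy_v\leq\sqrt{d-1}\,y_u^2+y_v^2/\sqrt{d-1}$ on each arc $(u,v)$ shows that its spectral radius is at most $2\sqrt{d-1}$. For fixed $d$, Corollary \ref{cor:balls} therefore weakens the assumption $r\gg(\ln\ln n)^2$ in \cite{MOP} to $r\gg\ln\ln n$.

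\section{The new eigenvalues of lifts of exponential order}\label{sec:large}

In this section, $d\geq3$ and $0<\eps\leq1$ are fixed. All constants, including the exponents in running times, may depend on $d$ and $\eps$, but not on $G$ or $\Gamma$.

\subsection{Abelian groups}

\begin{thm}\label{thm:abelian}
There are constants $c>0$ and $n_0$ with the following property. Let $G$ be a $d$-regular graph on $n\geq n_0$ vertices, and let $\Gamma$ be an abelian group of order $k$, where $2\leq k\leq e^{cn}$. Then
\[
\rho(G_\pi)\leq\lambda(G)+\eps
\]
for all but a fraction $e^{-cn}$ of the gain functions. Moreover, given $G$ and the multiplication table of $\Gamma$, such a gain function can be found deterministically in time polynomial in $nk$.
\end{thm}

\begin{proof}
Since $X_L=\emptyset$, the first statement follows from Proposition \ref{pro:regular}. With the constants from that proposition, let $\ell=\lceil\eta^{-1}\ln(nk)\rceil$. This is at most $4cn/\eta$ for large $n$, so \eqref{eq:regmoment} gives
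\[
\E\,\mathrm{S}_{2\ell}(G_\pi)\leq(\lambda(G)+\eps)^{2\ell}.
\]
We use the method of conditional expectations. That is, we fix the gains one by one, each time choosing one of the $k$ values that minimizes the conditional expectation of $\mathrm{S}_{2\ell}(G_\pi)$. This expectation never increases, so the resulting $\pi$ satisfies $\rho(G_\pi)^{2\ell}\leq\mathrm{S}_{2\ell}(G_\pi)\leq(\lambda(G)+\eps)^{2\ell}$.

It remains to compute the conditional expectations. For a closed walk $w$, let $\pi(w)$ be the product of the gains along $w$. As $\Gamma$ acts regularly, $\tr\sigma(\gamma)$ equals $k-1$ for $\gamma=1$, and $-1$ otherwise. Hence
\[
\mathrm{S}_{2\ell}(G_\pi)=\sum_{w}\left(k\cdot\mathbf{1}_{\{\pi(w)=1\}}-1\right),
\]
where the sum is over the closed walks of length $2\ell$. There are at most $nd^{2\ell}=(nk)^{O(1)}$ of these. Since $\Gamma$ is abelian, $\pi(w)$ is a product of powers of at most $2\ell$ independent gains, some of which have been fixed. Its conditional distribution can thus be computed exactly by at most $2\ell$ convolutions on $\Gamma$.
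\end{proof}

Mohanty, O'Donnell, and Paredes \cite{MOP} construct, deterministically and in time polynomial in $N$, a $d$-regular graph on $\Theta(N)$ vertices whose eigenvalues, apart from the largest one, are at most $2\sqrt{d-1}+\eps/2$ in absolute value. We apply Theorem \ref{thm:abelian}, with $\eps/2$, to this graph. An abelian group acts on the lift by the automorphisms $(v,i)\mapsto(v,\gamma i)$, so we obtain the following.

\begin{cor}\label{cor:explicit}
There is a constant $C$ with the following property. Given an abelian group $\Gamma$ of order $k\geq2$ and an integer $N\geq C\ln k$, one can construct, deterministically and in time polynomial in $Nk$, a $d$-regular graph on whose vertices $\Gamma$ acts freely by automorphisms with $\Theta(N)$ orbits, and whose eigenvalues, apart from the largest one, are at most $2\sqrt{d-1}+\eps$ in absolute value.
\end{cor}

\subsection{Arbitrary groups}

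For non-abelian groups, Proposition \ref{pro:regular} requires that few vertices lie on short cycles. For Ramanujan graphs, this is automatic.

\begin{thm}\label{thm:groups}
There are constants $c>0$ and $n_0$ with the following property. Let $G$ be a $d$-regular Ramanujan graph on $n\geq n_0$ vertices, and let $\Gamma$ be any transitive permutation group on $k$ points, where $2\leq k\leq e^{cn}$. Then
\[
\Prob\left(\rho(G_\pi)>2\sqrt{d-1}+\eps\right)\leq e^{-cn}.
\]
\end{thm}

\begin{proof}
Take $c$ and $L$ from Proposition \ref{pro:regular}. By Lemma \ref{lem:AGV}, we have $|X_L|\leq cn$ for large $n$, so the proposition applies.
\end{proof}

For $\Gamma=S_k$, the opposite regime, in which $G$ is fixed and $k\rightarrow\infty$, was settled by Bordenave \cite{Bor} and by Bordenave and Collins \cite{BC}. Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTV} proved an effective version for polynomials in random permutation matrices with matrix coefficients. The matrix $A(\pi)$ is such a polynomial, of degree $1$, with $|E|$ variables and coefficients of order $n$. Its norm is $2\sqrt{d-1}$ in the regular representation of the free group, and at most $d$ in every unitary representation. We only need the following weak form of their bound.

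\begin{lem}\cite[Section 3]{CGTV}\label{lem:CGTV}
There is a constant $C\geq1$ such that, for every connected $d$-regular graph on $n$ vertices and $\Gamma=S_k$, we have $\Prob(\rho(G_\pi)>2\sqrt{d-1}+\eps)\leq n^C/k$.
\end{lem}

The two regimes overlap, so all that matters is that the lift is large.

\begin{cor}\label{cor:allk}
Let $G$ be a $d$-regular Ramanujan graph on $n$ vertices and let $k\geq2$. The probability that all new eigenvalues of a uniformly random $k$-lift of $G$ are at most $2\sqrt{d-1}+\eps$ in absolute value tends to $1$ as $nk\rightarrow\infty$, uniformly in $G$ and $k$.
\end{cor}

\begin{proof}
If $k\leq n^{2C}$, then $n\geq(nk)^{1/(2C+1)}$ tends to infinity, and we apply Theorem \ref{thm:groups}. Otherwise $k\geq\sqrt{nk}$ tends to infinity, and Lemma \ref{lem:CGTV} bounds the probability of failure by $k^{-1/2}$.
\end{proof}

\section{The spectrum of a random signed graph via small signed subgraphs}\label{sec:spectrum}

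So far, we have compared $G_\pi$ with the unsigned subgraphs of $G$. For a general graph this can be wasteful, because the subgraphs with large spectral radius need not receive unfavorable signs. In this section, $k=2$, and we compare $G_\pi$ with its own signed subgraphs. For this, we replace $A^j$ by an equivariant function that has the same Frobenius norm for all $\pi$. We will use the following standard inequality for relative entropy.

\begin{lem}\label{lem:entropy}
Let $\omega$ and $\omega'$ be positive definite matrices with trace $1$. Then $\|\sqrt\omega-\sqrt{\omega'}\|_2^2\leq\tr\,\omega(\ln\omega-\ln\omega')$.
\end{lem}

\begin{proof}
Let $a_i$ and $a'_j$ be the eigenvalues, with orthonormal eigenvectors $y_i$ and $y'_j$. From $\ln t\leq t-1$ with $t=(a'_j/a_i)^{1/2}$, we get
\[
\left(\sqrt{a_i}-\sqrt{a'_j}\right)^2\leq a_i(\ln a_i-\ln a'_j)-a_i+a'_j.
\]
Multiply by $(y_i^\top y'_j)^2$ and sum over $i$ and $j$.
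\end{proof}

For $\theta\in[-d,d]$, let $B=A-\theta I$. Let $\mu(\pi)$ be the minimum of $\|B(\pi)y\|_2$ over all unit vectors $y$, which is the distance from $\theta$ to the spectrum of $G_\pi$. Let $\mu_s(\pi)$ be the minimum over the unit vectors with at most $s$ nonzero entries. Then $\mu\leq\mu_s\leq2d$ for $s\geq1$.

\begin{lem}\label{lem:gap}
For $0<\eta\leq1$, there is a constant $C=C(d,\eta)$ such that $\E(\mu_{C\ln n}-\mu)^2\leq4d\eta$ for every $\theta\in[-d,d]$.
\end{lem}

\begin{proof}
Let $\beta=16\eta^{-2}\ln n$, and define
\[
\omega=\frac{e^{-\beta B^2}}{\tr e^{-\beta B^2}}\quad\text{and}\quad f=\sqrt\omega.
\]
Then $f$ is equivariant and $\|f(\pi)\|_2=1$ for all $\pi$. We have
\[
\beta\tr\omega B^2=-\tr\omega\ln\omega-\ln\tr e^{-\beta B^2}\leq\ln n+\beta\mu^2,
\]
and hence
\begin{align}\label{eq:energy}
\|Bf\|\leq(\E\mu^2)^{1/2}+\eta/4.
\end{align}

We first show that $f$ is concentrated on small edge sets. Let $\pi'$ be obtained from $\pi$ by resampling the sign of an edge $e$. The term $\ln\tr e^{-\beta B^2}$ has the same mean at $\pi$ and at $\pi'$, so Lemma \ref{lem:entropy} gives
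\[
\|(I-J_e)f\|^2=\tfrac12\E\|f(\pi)-f(\pi')\|_2^2\leq-\tfrac{\beta}{2}\,\E\tr\left(\omega\,(I-J_e)(B^2)\right).
\]
Let $D$ be the diagonal matrix of degrees. Each entry of $A^2-D$ is a sum of products of the signs of two distinct edges. Thus, $\sum_e(I-J_e)(B^2)=2(A^2-D)-2\theta A$, and
\begin{align}\label{eq:influence}
\sum_F|F|\,\|f^F\|^2=\sum_e\|(I-J_e)f\|^2\leq\beta\,\E\tr\omega(D+\theta A-A^2)\leq\beta d^2,
\end{align}
where we used that the eigenvalues of $D+\theta A-A^2$ are at most $d+\theta^2/4$.

Let $\delta=(\eta/(8d))^2$, choose $L$ with $(1-\delta)^L\leq\delta/2$, and let $z=\lceil2\beta d^2/\delta\rceil$. We apply Proposition \ref{pro:local}, in which $s=2d^L(2z+1)\leq C\ln n$. For a family $\varphi=(\varphi_{Y,Z})$ of functions, we use the norm
\[
\|\varphi\|_*=\Big(\E_Y\sum_{Z\subseteq Y}\|\varphi_{Y,Z}\|^2\Big)^{1/2}.
\]
Write $Qf$ and $h$ for the families $(Q_{Y,Z}f)$ and $(h_{Y,Z})$. By $(c)$ and \eqref{eq:influence}, we have $\|Qf-h\|_*\leq\sqrt\delta$.

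Next, let $\Delta=A-A_Y$, and let $\deg_Y(v)$ be the number of edges of $Y$ at $v$. For $\varphi\in\mathcal H$ with rows $\varphi_v$, the Cauchy--Schwarz inequality gives
\[
\|\Delta\varphi\|^2\leq d\sum_{v}\deg_Y(v)\|\varphi_v\|^2.
\]
Since $\E_Y\deg_Y(v)\leq\delta d$ and $\sum_Z\|(Q_{Y,Z}f)_v\|^2=\|f_v\|^2$, it follows that both $\|Q(\Delta f)\|_*$ and $\|\Delta Qf\|_*$ are at most $d\sqrt\delta$. By \eqref{eq:commute}, we have $BQf=Q(Bf)-Q(\Delta f)+\Delta Qf$, and so
\begin{align}\label{eq:pieces}
\|BQf\|_*\leq\|Bf\|+2d\sqrt\delta.
\end{align}

The function $Q_{Y,Z}f$ is $\prod_{e\in Z}\pi(e)$ times a function of the signs outside $Y$. Its Frobenius norm therefore does not depend on the signs in $Y$. Parseval's identity for these signs gives $\sum_Z\|Q_{Y,Z}f(\pi)\|_2^2=1$ for every $\pi$, and hence $\|\mu_sQf\|_*^2=\E\mu_s^2$. Moreover, $\|\mu_sh\|_*\leq\|Bh\|_*$ by $(b)$. As $\mu_s\leq2d$ and $\rho(B(\pi))\leq2d$, we obtain
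\[
(\E\mu_s^2)^{1/2}\leq\|Bh\|_*+2d\sqrt\delta\leq\|BQf\|_*+4d\sqrt\delta\leq(\E\mu^2)^{1/2}+\eta,
\]
where the last step uses \eqref{eq:energy}, \eqref{eq:pieces}, and $6d\sqrt\delta=3\eta/4$. It follows that $\E(\mu_s-\mu)^2\leq\E\mu_s^2-\E\mu^2\leq4d\eta$. Since $\mu\leq\mu_{C\ln n}\leq\mu_s$, this finishes the proof.
\end{proof}

\begin{thm}\label{thm:spectrum}
Let $d\geq3$ and $0<\eps\leq1$. There is a constant $C=C(d,\eps)$ such that, for every graph $G$ of maximum degree at most $d$, the following holds for all but a fraction $\eps$ of the sign functions. For every eigenvalue $\lambda$ of $G_\pi$, there is a unit vector $y$ with at most $C\ln n$ nonzero entries and $\|A(\pi)y-\lambda y\|_2\leq\eps$. In particular,
\[
0\leq\rho(G_\pi)-\max_{|S|\leq C\ln n}\rho(G_\pi[S])\leq\eps.
\]
\end{thm}

\begin{proof}
Choose at most $4d/\eps$ points $\theta$ in $[-d,d]$ such that every point of this interval is within $\eps/3$ of one of them. Apply Lemma \ref{lem:gap} with $\eta=\eps^4/(144d^2)$. For each chosen point, Markov's inequality shows that $\mu_{C\ln n}>\mu+\eps/3$ has probability at most $36d\eta/\eps^2$. With probability at least $1-\eps$, this happens for none of the points.

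In that case, let $\lambda$ be an eigenvalue and take a chosen point $\theta$ with $|\theta-\lambda|\leq\eps/3$. Then $\mu\leq\eps/3$, so $\mu_{C\ln n}\leq2\eps/3$, and a vector that attains this minimum is as required. If $S$ is its support, then $\rho(G_\pi[S])\geq|y^\top A(\pi)y|\geq|\lambda|-\eps$, which gives the last statement.
\end{proof}

The order $\ln n$ in Theorem \ref{thm:spectrum} is best possible. To see this, let $H$ be a $d$-regular bipartite Ramanujan graph on $m$ vertices, which exists for arbitrarily large $m$ \cite{MSS}. Let $G$ consist of $2^{dm}$ disjoint copies of $H$, so that $m=\Theta(\ln n)$. Each copy has only positive edges with probability $2^{-dm/2}$, and hence $\rho(G_\pi)=d$ for almost all $\pi$. On the other hand, Lemma \ref{lem:small}, applied to $H$, shows that every signed subgraph on $o(\ln n)$ vertices has spectral radius at most $2\sqrt{d-1}+o(1)$.

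\end{document}
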